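\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,mathrsfs,bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\proof}{\noindent{\it Proof:\ }}
\newcommand{\qed}{\hfill\rule{6pt}{6pt}\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathscr F}
\newcommand{\HH}{\mathscr H}
\newcommand{\Ss}{\mathscr S}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\hf}{H_{\rm f}}
\newcommand{\pf}{P_{\rm f}}
\newcommand{\tot}{P_{\rm tot}}
\newcommand{\el}{P_{\rm el}}
\newcommand{\vp}{\hat\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}

\title{\sc Relaxation to the mass shell in the semi-relativistic Pauli-Fierz model}
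\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The translation invariant Hamiltonian
$$H=\sqrt{(-i\nabla-A)^2+M^2}+\hf,\qquad M>0,$$
of a spinless electron coupled to massless photons is studied at all energies, for every nonzero charge, and without infrared regularization. Let $E(P)$ be the bottom of the spectrum at total momentum $P$, and let $H_+$ and $P_+$ be the energy and momentum of the outgoing photons. It is proven that
$$H=E(\tot-P_+)+H_+ .$$
Thus Compton scattering is asymptotically complete in the sense of energy and momentum. Near the electron every state relaxes to dressed ground states, and the asymptotic velocity is $\nabla E$ wherever this gradient exists. Moreover the spectrum of every fiber Hamiltonian $H(P)$ is purely absolutely continuous above $E(P)$.
\end{abstract}

\section{Introduction}
\subsection{Fundamental facts}
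Hidaka and Hiroshima \cite{HH} proved that the semi-relativistic Pauli-Fierz (SRPF) Hamiltonian is self-adjoint on its natural domain for all values of the coupling constant. The model therefore has a unique time evolution. Here we ask what this evolution does at large times, again for all couplings. One expects a freely moving electron to radiate until it reaches the lowest energy allowed by its remaining momentum. We prove this.

Let $\F$ be the Boson Fock space over $\h=L^2(\RR^3\times\{1,2\})$. The variable $k$ includes the polarization index, and the polarization vector $\eps(k)$ depends on $k$ only through its direction and this index. We write $a(g)=\int\overline{g(k)}a(k)dk$, $\phi(g)=a(g)+a^\dagger(g)$ and $W(g)=e^{i\phi(g)}$. The field energy and momentum are $\hf=d\Gamma(|k|)$ and $\pf=d\Gamma(k)$, and
$$A(x)=\int \eps(k)h(k)\big(e^{-ik\cdot x}a^\dagger(k)+e^{ik\cdot x}a(k)\big)dk,\qquad h(k)=\frac{\vp(k)}{\sqrt{2|k|}}.$$
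The coupling constant is contained in $\vp$. The following is assumed throughout.

\begin{assumption}
$M>0$, and $\vp\in C_{\rm c}^\infty(\RR^3)$ is real and radial with $\vp(0)\neq0$.
\end{assumption}

The last condition says that the total charge is not zero. On $\HH=L^2(\RR^3)\otimes\F$ let
$$H=\sqrt{(-i\nabla-A(x))^2+M^2}+\hf,\qquad \tot=-i\nabla+\pf .$$
For $P\in\RR^3$ we put
$$\pi(P)=P-\pf-A(0),\quad X(P)=\pi(P)^2+M^2,\quad T(P)=X(P)^{1/2},\quad H(P)=T(P)+\hf .$$

\begin{prop}{\rm\cite{HH,Hir}}
$X(P)$ is essentially self-adjoint on $D(\pf^2)\cap D(\hf)$. $H$ is self-adjoint on $D(|\nabla|)\cap D(\hf)$, and $H(P)$ is self-adjoint on $D(\hf)$. In the spectral representation of $\tot$ we have $H\cong\int^\oplus H(P)dP$.
\end{prop}

The function $E(P)=\inf\sigma(H(P))$ is called the mass shell.

\subsection{Asymptotic photons}
For $g\in C_{\rm c}^\infty((\RR^3\setminus\{0\})\times\{1,2\})$ let $g_t=e^{-it|k|}g$. The next proposition is of a standard type \cite{FMS,FGS01}. Its proof is in Appendix \ref{appC}.

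\begin{prop}\label{fields}
The limits $W_+(g)=\text{\rm s-}\lim_{t\to\infty}e^{itH}W(g_t)e^{-itH}$ exist. For each $\sigma>0$, those with ${\rm supp}\,g\subset\{|k|>\sigma\}$ form a multiple of the Fock representation. Let $H_+^\sigma$ and $P_+^\sigma$ be $d\Gamma(|k|)$ and $d\Gamma(k)$ in this representation. All these operators commute with each other and with $H$ and $\tot$. As $\sigma\downarrow0$ they converge in the strong resolvent sense to operators $H_+$ and $P_+$ with $|P_+|\leq H_+\leq H$.
\end{prop}

The momentum left to the electron is $\el=\tot-P_+$.

\subsection{Main results}
\begin{theorem}\label{main}
$H=E(\el)+H_+$.
\end{theorem}

Next we describe the state near the electron. Let $\mathfrak A$ be the $C^*$-algebra of bounded operators $B$ which commute with $\tot$ and satisfy $\|[B,W(g_t)]\|\to0$ as $t\to\infty$ for every $g$. It contains the Weyl operators of the field seen from the electron, and the velocity $v=i[H,x]$ (Lemma \ref{local}). Let $\chi_\delta(p)$ be the spectral projection of $(H,\tot)$ for the open ball of radius $\delta$ around $(E(p),p)$. A {\it dressed ground state of momentum $p$} is a weak-$*$ limit point on $\mathfrak A$, as $\delta\downarrow0$, of states given by unit vectors in ${\rm Ran}\,\chi_\delta(p)$. For $B=B^*\in\mathfrak A$ let $B^-(p)$ and $B^+(p)$ be the smallest and the largest expectation of $B$ in these states.

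Let $\mathscr R$ be the set where $E$ is differentiable. Its complement is contained in countably many spheres, since $E$ is radial and $E(P)-C|P|^2$ is concave by Lemma \ref{ext}.

\begin{theorem}\label{main2}
Let $\psi\in\HH$ and $\psi_t=e^{-itH}\psi$, and let $\mu_\psi$ be the spectral measure of $\el$ in $\psi$.

{\rm(1)} For every $B=B^*\in\mathfrak A$,
$$\int B^-d\mu_\psi\leq\liminf_{t\to\infty}(\psi_t,B\psi_t)\leq\limsup_{t\to\infty}(\psi_t,B\psi_t)\leq\int B^+d\mu_\psi .$$
In particular the limit exists if the dressed ground state is unique for $\mu_\psi$-a.e.\ $p$.

{\rm(2)} If $\psi=1_{\mathscr R}(\el)\psi$, then $\displaystyle\lim_{t\to\infty}\frac1t\int_0^te^{isH}ve^{-isH}\psi\,ds=\nabla E(\el)\psi$.
\end{theorem}

\begin{theorem}\label{main3}
For every $P\in\RR^3$ the spectrum of $H(P)$ in $(E(P),\infty)$ is purely absolutely continuous.
\end{theorem}

We do not determine the infrared representation of the outgoing field, the number of dressed ground states, or whether $\el$ has a singular spectral part. Hence the unitarity of an infraparticle wave operator, which would be stronger than Theorem \ref{main}, is not claimed. The case $M=0$ is not covered.

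The main task is to exclude an excited electron which does not radiate. No small parameter is available for a golden rule or a positive commutator, and we use analyticity instead. In a non-radiating state all amplitudes for the emission of photons vanish. By continuing two nearly collinear photons in their angles and to high frequency, we obtain a modulation of the mass whose four-momentum is no longer restricted to the light cone. Such modulations generate all polynomials in the field, and none of these can then take the state to the bottom of the spectrum. This is absurd unless the state is there already. One difficulty is particular to relativistic kinematics: an electron which absorbs a hard photon moves almost at the speed of light and stays in resonance with it. This resonance is controlled in Lemmas \ref{high} and \ref{many}.

\subsection{Literature and organization}
The splitting of the energy-momentum into a photon part and a charge part goes back to Fr\"ohlich, Morchio and Strocchi \cite{FMS}. See \cite{Buc} for asymptotic completeness in charged sectors of quantum electrodynamics. The closest earlier results are the following two. Fr\"ohlich, Griesemer and Schlein \cite{FGS04} prove asymptotic completeness of Compton scattering, including the unitarity of the wave operator, for a scalar field with an infrared cutoff, at small coupling and bounded energy. Chen, Faupin, Fr\"ohlich and Sigal \cite{CFFS} prove the statement of Theorem \ref{main3} for the non-relativistic model at small coupling and $|P|\leq1/40$. They also formulate the relaxation to the mass shell as an expected property. Theorem \ref{main2}(1) is a version of it for the SRPF model.

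Without infrared cutoff, scattering states are constructed at small coupling in \cite{Piz,CFP}. For bound electrons and the spin-boson model see \cite{FS,DGK}, and for massive bosons below the two-boson threshold see \cite{DM}. The SRPF mass shell is studied in \cite{MS,KM}.

We borrow several ideas. The square root is represented by an extension problem as in \cite{CS}. Lemma \ref{division} is modelled on Agmon's argument for embedded eigenvalues \cite{Agm}, and Lemma \ref{enss} on the method of Enss \cite{Ens}. The analytic continuations are of the kind used for dispersion relations and retarded products \cite{GGT,GLZ}.

Section 2 contains resolvent estimates at complex momenta. Non-radiating excited states are excluded in Section 3. The main theorems are proven in Section 4. Some estimates are deferred to the appendices.

\section{Complex momenta}
For real $P$ define $\E(P):\F\to L^2(\RR_+;\F)$ by $(\E(P)\psi)(s)=e^{-sT(P)}\psi$. Among all $u$ with $u(0)=\psi$, this function minimizes
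$$\|u\|_P^2=\int_0^\infty\big(\|u'\|^2+\|T(P)u\|^2\big)ds,$$
and the minimum is $(\psi,T(P)\psi)$. Let $\mathscr V_P=\{u:\|u\|_P<\infty,\ u(0)=0\}$, and let $R(P):\mathscr V_P^*\to\mathscr V_P$ be the inverse of $-\partial_s^2+X(P)$.

\begin{lem}\label{ext}
There is $0<\eta_0\leq\min(1,M/2)$ such that $R$, $\E$ and $T$ extend holomorphically to $|\Im P|<\eta_0$. For real $P'$ at bounded distance from $P$, the operators
$$R(P):\mathscr V_{P'}^*\to\mathscr V_{P'},\qquad \E(P)-\E(P'):\F\to\mathscr V_{P'},\qquad T(P)-T(P'):\F\to\F$$
are bounded uniformly in $P'$. For real $P$ we have $v(P)=\nabla T(P)=2\E(P)^*\pi(P)\E(P)$, and $\|n\cdot v(P)\|\leq1$ for unit vectors $n$.
\end{lem}
\proof
Let $P$ be real. Operator monotonicity of the square root gives $\pm n\cdot\pi\leq T$. Since $2\int_0^\infty Te^{-2sT}ds=1$, we get $\|2\E^*n\cdot\pi\E\|\leq1$. For small $\zeta\in\CC^3$, the operator $Y=X(P+\zeta)-X(P)=2\zeta\cdot\pi+\zeta^2$ has norm $O(|\zeta|)$ from $\mathscr V_P$ to $L^2$ and from $L^2$ to $\mathscr V_P^*$. So $R(P+\zeta)$ is given by a Neumann series, and
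\begin{equation}\label{pert}
\E(P+\zeta)=\E(P)-R(P+\zeta)Y\E(P),\qquad T(P+\zeta)=T(P)+\E(P)^*Y\E(P+\zeta).
\end{equation}
These identities hold for real $\zeta$ by Green's formula, and they define the extensions. No constant depends on $P$, and a bounded distance is covered in finitely many steps.
\qed

By continuation, $u=\E(P)\psi$ satisfies $u'=-T(P)u$, and $T(P)^*=T(\bar P)$ and $T(P)^2=X(P)$ as forms. Green's formula reads
\begin{equation}\label{green}
\E(\bar P)^*(-\partial_s^2+X(P))w=w'(0)+T(P)w(0).
\end{equation}
The next lemma says that an electron of bounded energy is strictly slower than light.

\begin{lem}\label{range}
For a unit vector $\psi\in D(\hf)$ we have $\tau=\Re(\psi,T(P)\psi)>0$ and
\begin{equation}\label{nr}
|\Im(\psi,T(P)\psi)|\leq|\Im P|\Big(1-\frac{M^2}{16\tau^2}\Big).
\end{equation}
\end{lem}
\proof
Write $\zeta=\Im P=|\zeta|n$, $\pi=\pi(\Re P)$, $T(P)=T_1+iT_2$ with $T_1,T_2$ self-adjoint, and $u=\E(P)\psi$. Integration by parts gives
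$$(\psi,T(P)\psi)=\int_0^\infty\big(\|u'\|^2+\|\pi u\|^2+(M^2-\zeta^2)\|u\|^2+2i(u,\zeta\cdot\pi u)\big)ds .$$
Hence $T_1>0$ and $\int\|u'\|^2\leq\tau$. The real part of $T(P)^2=X(P)$ gives $T_1^2\geq\pi^2+M^2/2$. Therefore
$$\pm n\cdot\pi\leq(T_1^2-M^2/2)^{1/2}\leq T_1-\tfrac14M^2T_1^{-1}.$$
We have $2\int(u,T_1u)=-2\Re\int(u,u')=1$, and so $\int\|u\|^2\geq1/(4\tau)$. By the Schwarz inequality $\int(u,T_1^{-1}u)\geq2(\int\|u\|^2)^2\geq1/(8\tau^2)$. Together these give (\ref{nr}).
\qed

For $Q=(z,P)\in\CC^4$ let $G(Q)=(H(P)-z)^{-1}$. Lemma \ref{range} locates the numerical range of $H(P)$ and of its adjoint. With $\langle z\rangle=1+|z|$ it gives
\begin{align}
\|G(Q)\|&\leq(|\Im z|-|\Im P|)^{-1}&&\text{if }|\Im P|<|\Im z|,\label{Ga}\\
\|G(Q)\|&\leq C\langle z\rangle^2|\Im z|^{-1}&&\text{if }|\Im P|\leq(1+c\langle z\rangle^{-2})|\Im z|,\ 0<|\Im z|\leq1,\label{Gb}
\end{align}
and $\|G(Q)\|\leq|\Re z|^{-1}$ if $\Re z<0$. Let $V=\{y\in\RR^4\setminus\{0\}:y^0\geq|\bm y|\}$. For $Q$ in a bounded set there is thus an open cone
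$$\mathscr C=\{y^0>v_0|\bm y|\}\supset V,\qquad v_0<1,$$
such that $G$ is holomorphic and $\|G(Q)\|\leq C/|\Im Q|$ for small $\Im Q\in\pm\mathscr C$.

We write $L(Q)u=f$ for the boundary value problem
$$(-\partial_s^2+X(P))u=f,\qquad -u'(0)+(\hf-z)u(0)=0 .$$
If $G(Q)$ exists, then by (\ref{green}) its unique solution is $u=\G(Q)f$, where
\begin{equation}\label{GG}
\G(Q)=R(P)+\E(P)G(Q)\E(\bar P)^*,\qquad \G(Q)^*=\G(\bar Q).
\end{equation}
We use the Fr\'echet spaces $\F_\infty=\bigcap_mD(\hf^m)$ and $\Ss=\bigcap_mH^m(\RR_+;D(\hf^m))$.

\begin{lem}\label{weights}
{\rm(1)} $R(P)$, $\E(P)$, $\E(\bar P)^*$ and $T(P)$ act continuously between the spaces $\F_\infty$ and $\Ss$. On $\F_\infty$ the operators $T(P)$ and $\E(P')^*\E(P)$ obey bounds which are polynomial in $P,P'$, of a degree independent of the seminorm.

{\rm(2)} $G(Q)$ on $\F_\infty$ and $\G(Q)$ on $\Ss$ obey bounds $C(1+\|G(Q)\|)$, locally uniformly in $Q$. For real $P$, $\F_\infty=\bigcap_mD(H(P)^m)$ with equivalent seminorms, locally uniformly in $P$.

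{\rm(3)} If unit vectors $\psi_j$ are bounded in $\F_\infty$ and $(H(p)-e)\psi_j\to0$, then $\limsup_j\|(1+\hf)^{l/2}\psi_j\|\leq C^{l+1}l!$ for all $l$.
\end{lem}
\proof See Appendix \ref{appA}.\qed

\begin{lem}\label{prop}
For $f\in C_{\rm c}^\infty(\RR^4)$ there is $v_1<1$ such that, for all $m$ and $|y|\geq v_1|t|$,
$$\Big\|\int e^{iry}e^{-itH(P+rn)}f(H(P+rn),P+rn)\,dr\Big\|\leq C_m(1+|t|+|y|)^{-m},$$
uniformly in $P\in\RR^3$ and $n\in S^2$.
\end{lem}
\proof
By Stone's formula the integral is the difference of two integrals over $(z,r)\in\RR^2$ of $e^{i(ry-zt)}f$ times a boundary value of $G(z,P+rn)$. Choose $v_0<v'<v_1<1$. Using an almost analytic extension of $f$, move them to $\Im(z,r)=s(\pm v',{\rm sgn}\,y)$, $s>0$. There $\|G\|\leq C/s$ and $|e^{i(ry-zt)}|\leq e^{-cs(|t|+|y|)}$, while $\bar\partial f=O(s^\infty)$. Stokes' theorem gives the bound.
\qed

\section{Absence of non-radiating excited states}
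In this section $\F$ may be replaced by $\mathscr K\otimes\F$ with any auxiliary Hilbert space $\mathscr K$. Let $\Sigma=\{k:\vp(k)\neq0\}$, and fix finite rank projections $\Pi_l$ on $\h$ which increase to $1_\Sigma$. Define $b:D(\hf^{1/2})\to\h\otimes\F$ by $(b\psi)(k)=|k|^{1/2}a(k)\psi$.

\begin{theorem}\label{liou}
Let $\psi_j$ be unit vectors, bounded in $\F_\infty$, such that $(H(p)-e)\psi_j\to0$ and
\begin{equation}\label{tight}
\lim_{l\to\infty}\limsup_{j\to\infty}\|(1-\Pi_l)b\psi_j\|=0 .
\end{equation}
Then $e=E(p)$.
\end{theorem}

Condition (\ref{tight}) says that no field energy escapes to infinity. The number of soft photons may diverge, so $\psi_j$ may still tend weakly to zero. We therefore fix a free ultrafilter and pass to ultrapowers. For $Z=\F,\F_\infty,\Ss$ let $\tilde Z$ be the space of bounded sequences in $Z$, modulo those whose Hilbert norm tends to zero along the ultrafilter. For such a sequence all seminorms tend to zero, by interpolation. So $\tilde Z$ is a Fr\'echet space with the limits of the seminorms. All operators above act componentwise, with the same bounds. We put
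$$\Psi=[\psi_j],\qquad Q_0=(e,p),\qquad u_\emptyset=\E(p)\Psi .$$
Then $H(p)\Psi=e\Psi$ and $L(Q_0)u_\emptyset=0$.

Write $\F=\F_\sigma\otimes\F_\sigma'$, where $\F_\sigma$ is the Fock space over $L^2(\Sigma\cap\{|k|>\sigma\})$, and let $H'_\sigma$ be the field energy of the second factor. Call $\theta\in\tilde\F$ {\it normal} if, for every $\sigma>0$, $B_l\theta\to0$ whenever $B_l\to0$ strongly in $B(\F_\sigma)$. The photon number of $\psi_j$ in $\F_\sigma$ is bounded, and by (\ref{tight}) it is concentrated, up to a small error, in finitely many modes. Hence $\Psi$ is normal. By (\ref{tight}) also
\begin{equation}\label{soft}
\lim_{\sigma\downarrow0}(\Psi,H_\sigma'\Psi)=0 .
\end{equation}
The vectors $\pi_\mu(p)\Psi$ are normal too. Indeed $\pi_\mu(p)$ is a sum of two operators acting on one factor each, and on $\tilde\F_\infty$ both are limits of their bounded truncations in the field energy.

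\subsection{Response functions}
A {\it photon} is a pair $(\kappa,\eps)$ with $\kappa=\omega N$, $N=(1,n)$, $\omega\in\CC$, $n\in S^2$ and $\eps\cdot n=0$. In Lemma \ref{one} we also use complex $n$ with $n\cdot n=1$. Fix $\Lambda_0>0$ such that $\vp(k)\neq0$ for $|k|<\Lambda_0$. A photon is {\it emitted} if $-\Lambda_0<\omega<0$. A {\it mass insertion} is a vector $\kappa\in\CC^4$. For a finite family $I$ of photons and mass insertions put $Q_I=(z_I,P_I)=Q_0+\sum_{i\in I}\kappa_i$, and consider the equations
\begin{align}
L(Q_I)u_I&=F_I,\label{rec}\\
F_I&=2\sum_{i\ {\rm photon}}\eps_i\cdot\pi(P_I)u_{I\setminus i}-2\sum_{\{i,l\}\ {\rm photons}}\eps_i\cdot\eps_l\,u_{I\setminus\{i,l\}}-2\sum_{i\ {\rm mass}}u_{I\setminus i}.\nonumber
\end{align}
They describe the multilinear response of $\Psi$ to external plane waves added to $A$ and to $M^2$. Where $\G(Q_I)$ exists we solve them recursively by $u_I=\G(Q_I)F_I$.

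Let $F(q)\in\tilde\Ss$ be holomorphic near an open set $U\subset\RR^4$. We say that $F$ is {\it null} on $U$ if the two boundary values of $\G(Q_0+q)F(q)$, as $\Im q\to0$ in $\pm\mathscr C$, agree on $U$. In physical terms, $F$ causes no transition with energy-momentum transfer in $U$. We use the following standard facts on boundary values of holomorphic functions of polynomial growth \cite[Section 3.1]{Hor}, \cite[Section 2-5]{SW}.
\begin{itemize}
\item[(a)] The boundary values exist as distributions on each line with direction in $\mathscr C$ and depend continuously on the line. So nullity can be tested on a foliation by such lines.
\item[(b)] If holomorphic functions are $o(1)t^{-m}$ at $q+ity$, uniformly in small $t>0$ and locally uniformly in $q$, then their boundary values tend to zero. In particular nullity is preserved under locally uniform limits and under analytic continuation in parameters.
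\item[(c)] $F$ is null if and only if $F=L(Q_0+q)u$ with $u$ holomorphic near $U$ (the edge-of-the-wedge theorem).
\end{itemize}

\begin{lem}\label{division}
Let $Q(y)\in\RR^4$ be real analytic on an open subset of $\RR^d$, with $Q(y+ty_0)=Q(y)+tN_0$ for some $y_0$ and some $N_0=N_0(y)\in V$. Suppose that $w\in L^2_{\rm loc}(dy;\tilde\Ss)$ and that $L(Q(y))w(y)=F(y)$ is real analytic. Then $w$ is real analytic.
\end{lem}
\proof
The functions $w_\pm=\G(Q(y))F(y)$ are holomorphic, of polynomial growth, for small $\Im y$ in narrow open cones around $\pm y_0$. By the edge-of-the-wedge theorem it suffices to show that both have the boundary value $w$. The vector $w(y)$ solves the problem at $y+ity_0$ up to errors $O(t)(1+\|w(y)\|)$ in the equation and the boundary condition, where $\|w\|$ is a suitable seminorm. So for $\theta\in\tilde\Ss$,
$$|(\theta,w_\pm(y+ity_0)-w(y))|\leq C|t|\big(1+\|G(Q(y)-itN_0)\xi(y)\|\big)(1+\|w(y)\|),$$
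where $\xi(y)=\E(P(y))^*\theta$ and $\pm t>0$. Now $|t|\|G\|$ is bounded and $\xi(y)$ has separable range. By dominated convergence it remains to show that $t\,G(Q(y)+itN_0)\xi\to0$ for a fixed $\xi\in\tilde\F$ and a.e.\ $y$.

Let $t>0$; the other sign is similar. By (\ref{nr}), $\Im(\xi,G\xi)$ is a nonnegative harmonic function on each complex line in the direction $y_0$, and
$$ct\|G\xi\|^2\leq\Im(\xi,G\xi)+ct\|\xi\|^2 .$$
Here we used that the number $\tau$ of Lemma \ref{range} is bounded for the normalized vector $G\xi$ if $\|G\xi\|\geq\|\xi\|$. By Fatou's theorem the right-hand side stays bounded for a.e.\ $y$. Hence $\|G\xi\|=O(t^{-1/2})$.
\qed

\begin{lem}\label{emit}
For families $I$ of emitted photons, (\ref{rec}) has solutions $u_I$ which are real analytic in the photon data.
\end{lem}
\proof
Let $\theta=[\theta_j]\in\tilde\Ss$. On compact sets away from $k_i=0$, the map $g\mapsto[\int g\,a(k_1)\cdots a(k_m)\theta_j]$ is Hilbert--Schmidt for each seminorm. We denote its $L^2_{\rm loc}$ kernel by $a(k_1)\cdots a(k_m)\theta$. With $k_i=-\omega_in_i$ and $\eps_i=\eps(k_i)$ put
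\begin{equation}\label{ann}
u_I=\prod_{i\in I}\frac{a(k_i)}{h(k_i)}\,u_\emptyset ,
\end{equation}
and extend this linearly in the polarizations. We have
\begin{equation}\label{pull}
a(k)\pi(P)=\pi(P-k)a(k)-h(k)\eps(k),\qquad a(k)\hf=(\hf+|k|)a(k).
\end{equation}
The coefficients are finite sums of functions of $k$ times fixed operators, so these identities hold for the kernels. They turn $L(Q_0)u_\emptyset=0$ into (\ref{rec}). Now apply Lemma \ref{division} inductively, with $y_0$ the simultaneous shift of all $\omega_i$.
\qed

\subsection{Leaving the light cone}
For real $P$ let $\tn u_P=\|u(0)\|+\|u-\E(P)u(0)\|_P$, and let $\tn\cdot_P^*$ be the dual norm with respect to the $L^2$ pairing. For complex $P$ we use the norms at $\Re P$.

\begin{lem}\label{high}
{\rm(1)} The norms at two momenta a bounded distance apart are equivalent. The operators $1$ and $\pi_\mu(P)$ are bounded from $\tn\cdot_P$ to $\tn\cdot_P^*$, and $\tn{\G(Q)f}_P\leq C(1+\|G(Q)\|)\tn f_P^*$. All this is uniform in $P$.

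{\rm(2)} $\tn f_P^*=O(|P|^{-1})$, uniformly for $f$ in bounded subsets of $\tilde\Ss$.

{\rm(3)} Let $\kappa\in\CC^4$ satisfy $(\kappa^0)^2=\bm\kappa\cdot\bm\kappa$, $\Omega=\Re\kappa^0\to\infty$, $\Im\kappa^0\geq c>0$ and $\bm\kappa/\kappa^0\to n\in S^2$. Suppose that (\ref{Gb}) applies to $Q_0+\kappa$. Then
$$\tn{\G(Q_0+\kappa)\pi_\mu(p)u_\emptyset}_{p+\bm\kappa}=o(\Omega).$$

{\rm(4)} For real $P,P'$ and $\Omega\to\infty$, in $\F_\infty$ and uniformly on its bounded subsets,
$$T(P+\Omega n)-\Omega\to n\cdot\pi(P),\quad \Omega\,\E(P+\Omega n)^*\E(P')\to1,\quad\Omega\,\E(P')^*\E(P+\Omega n)\to1 .$$
\end{lem}
\proof See Appendix \ref{appB}.\qed

\begin{lem}\label{one}
There are arbitrarily small $q_*\in\RR^4$ near which the constant function $u_\emptyset$ is null.
\end{lem}
\proof
Fix $\lambda_*\in(-\Lambda_0,0)$. Let $N=(1,n)$, let $d\perp n$ be a small nonzero real vector, and put $q=\lambda N+(0,d)$. We use the coordinates $\kappa^\pm=\kappa^0\pm n\cdot\bm\kappa$ and $\kappa^\perp$, in which the light cone is $\kappa^+\kappa^-=\kappa^\perp\cdot\kappa^\perp$. For $\Im\zeta>0$ define
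$$\kappa_1^+=\zeta,\quad\kappa_1^\perp=\beta d,\quad\kappa_1^-=\frac{\beta^2d^2}{\zeta},\quad\kappa_2=q-\kappa_1,\qquad\beta=\frac1{1+\sqrt{1-2\lambda/\zeta}} .$$
Both vectors lie on the complex light cone, and $|\beta|\leq1$. Give both the same real unit polarization $\eps\perp n,d$. Then
\begin{equation}\label{F12}
F_{\{1,2\}}=2\eps\cdot\pi(p)(u_{\{1\}}+u_{\{2\}})-2u_\emptyset .
\end{equation}
For $d=0$ and $\zeta=\lambda=\lambda_*$ we have two emitted photons. So we can fix $\eta>0$ so small that, for small $d$, the data with $|\zeta-\lambda_*-i\eta|<\eta/8$ and $|\lambda-\lambda_*|<\eta/8$ lie in the domain of holomorphy given by Lemma \ref{emit}.

Let $\zeta$ run along the half-line $\Im\zeta=\eta$, $\Re\zeta\geq\lambda_*$, with $\lambda$ in this complex disc. There $|\Im\kappa_i^+|\geq3\eta/4$, $\Im\kappa_i^\perp=O(|d|\langle\zeta\rangle^{-1})$ and $\Im\kappa_i^-=O(d^2\langle\zeta\rangle^{-2})$. Hence
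$$|\Im\bm\kappa_i|^2-(\Im\kappa_i^0)^2=|\Im\kappa_i^\perp|^2-\Im\kappa_i^+\,\Im\kappa_i^-=O(d^2\langle\zeta\rangle^{-2}).$$
For small $d$, therefore, (\ref{Gb}) applies to $Q_0+\kappa_i$ along the whole half-line. So $u_{\{i\}}=2\G(Q_0+\kappa_i)\eps\cdot\pi(p)u_\emptyset$ is holomorphic near it. Near the starting point these functions agree with those of Lemma \ref{emit}, by uniqueness, and $F_{\{1,2\}}=L(Q_0+q)u_{\{1,2\}}$ with $u_{\{1,2\}}$ holomorphic. Thus $F_{\{1,2\}}$ is null on the segment $\lambda\mapsto q$, first near the starting point and then, by continuation, for all $\zeta$ on the half-line.

Let $\Re\zeta\to\infty$. We have $\tn{u_{\{1\}}}=o(|\zeta|)$ by Lemma \ref{high}(3). Also $\tn{u_{\{2\}}}=O(|\zeta|^{-1})$, because the energy is then negative. By Lemma \ref{high}(2), the first term of (\ref{F12}) tends to zero against bounded subsets of $\tilde\Ss$, uniformly in $\lambda$. By Lemma \ref{weights}(2) and (b), $u_\emptyset$ is null on the segment. Finally $(\lambda,n,d)\mapsto q$ is a submersion for $d\neq0$. So a family of these segments foliates an open set, and (a) applies.
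\qed

\begin{lem}\label{many}
Let $\lambda_0<0$, and let $U\subset\RR^4$ be the open ball of radius $|\lambda_0|/4$ around $(\lambda_0,0)$. There is $m_0$ with the following property. Let $I$ consist of a mass insertion with index $0$, of $l$ further mass insertions, and of $m$ photons, where $2l+m\geq m_0$. Suppose that
\begin{equation}\label{ret}
\Im\kappa_i\in V\quad(i\neq0),\qquad\sum_{i\neq0}\Im\kappa_i^0<\eta_0/2,\qquad\kappa_0=q-\sum_{i\neq0}\kappa_i .
\end{equation}
Then $F_I$, as a function of $q$, is null on $U$.
\end{lem}
\proof
For real $q$ and a nonempty proper subset $J$ of $I$, we have $\Im Q_J\in V$ if $0\notin J$ and $\Im Q_J\in-V$ if $0\in J$. By (\ref{Gb}), $F_I$ is thus defined and holomorphic near the set (\ref{ret}). We use induction on $l$.

{\bf(Step 1)} Let $l=0$. Take $|q_*|<|\lambda_0|/8$ as in Lemma \ref{one}. By (c), the equation $L(Q_0+\kappa_0)u_{\{0\}}=-2u_\emptyset$ has a solution which is holomorphic near $\kappa_0=q_*$. Replace $u_\emptyset$ by $u_{\{0\}}$ in (\ref{ann}). This gives solutions $u_{J\cup\{0\}}$ of (\ref{rec}) for emitted photons $J$. By Lemma \ref{division} they are real analytic, jointly in $\kappa_0$ and the photon data.

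For $q\in U$ the vector $q-q_*$ lies in the open backward light cone. So it is a sum of $m$ emitted photon momenta for every $m\geq m_0$, if $m_0$ is large. For nearby data satisfying (\ref{ret}), these solutions agree with the recursive ones on proper subsets, and $F_I=L(Q_0+q)u_I$ is null near $q$. The set of photon data satisfying (\ref{ret}) is connected. Analytic continuation proves the claim for $l=0$.

{\bf(Step 2)} Suppose the claim holds for $l-1$, and let the index $1$ be a mass insertion. First let
\begin{equation}\label{special}
\kappa_1=\zeta N+(0,d),\qquad\Im\zeta>0,\quad N=(1,n),\quad 0\neq d\perp n,
\end{equation}
where $N$ is not parallel to any $\Im\kappa_i$, $i\neq0,1$. Replace this insertion by the two photons
$$\kappa=(\zeta/2+\Omega)\Big(1,\frac{\Omega n+d}{|\Omega n+d|}\Big),\qquad\kappa'=(\zeta/2-\Omega)N,$$
with a common real unit polarization $\eps\perp n,d$. Then $\kappa+\kappa'\to\kappa_1$ as $\Omega\to\infty$. The source $F^\Omega$ of the new family is null by the induction hypothesis.

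Expand $F^\Omega$ by (\ref{rec}) into chains $Y_r\G\cdots\G Y_1u_\emptyset$. Each vertex $Y$ absorbs one index or two photons. The sum of the chains in which $\kappa$ and $\kappa'$ share a vertex converges to $F_I$, locally uniformly in $q$. We show that any other chain $F$ does not contribute to the boundary values in the limit. Take $\delta>0$ so small that $y^\pm=\pm N-(\delta,0)\in\pm\mathscr C$. By (b) it suffices to show, for $\theta\in\tilde\Ss$, that
\begin{equation}\label{goal}
\big(\theta,\G(Q_0+q+ity^\pm)F(q+ity^\pm)\big)=o(1)\,t^{-2}\qquad(\Omega\to\infty).
\end{equation}

The momentum is of size $\Omega$ between the vertices containing $\kappa$ and $\kappa'$, and it is bounded elsewhere. Since $\eps$ is orthogonal to $\bm\kappa$ and $\bm\kappa'$, these two vertices can be evaluated at the bounded momenta next to them. Hence the left-hand side of (\ref{goal}) has the form
$$(f',\G(Q_{J_r})Y\cdots Y\G(Q_{J_1})f),$$
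where all the $P_{J_i}$ are of size $\Omega$, and $f$ and $tf'$ are bounded in $\tilde\Ss$. By Lemma \ref{high}(1),(2) it is at most
\begin{equation}\label{crude}
Ct^{-1}\Omega^{-2}\prod_i(1+\|G(Q_{J_i})\|).
\end{equation}
If $\kappa'$ comes first, the energies are negative and all these resolvents are bounded. If $\kappa$ comes first, then $\Im Q_J$ is uniformly timelike, so that $G(Q_J)$ is bounded by (\ref{Ga}), with two exceptions.

The first is the set $J$ of all indices except $\kappa'$. There $\Im Q_J=-(\Im\zeta/2\mp t)N-(t\delta,0)$, and (\ref{Ga}) gives $\|G(Q_J)\|\leq1/(t\delta)$. The second is $J_1=\{\kappa\}$. There $f=2\eps\cdot\pi(p)u_\emptyset$, and by Lemma \ref{high}(3) the factor $1+\|G(Q_{J_1})\|$ in (\ref{crude}) can be replaced by $o(\Omega^2)$. In all cases (\ref{goal}) follows. So $F_I$ is null for $\kappa_1$ as in (\ref{special}).

{\bf(Step 3)} The tangent vectors to the family (\ref{special}) include $N$ and $(0,d')$ with $d'\perp n$. Rotating $n$ towards $d$ gives also $\zeta(0,d/|d|)-|d|(0,n)$. These span $\CC^4$. A holomorphic function of $\kappa_1$ which vanishes on this family therefore vanishes identically. By (b), $F_I$ is null for all $\kappa_1$ allowed by (\ref{ret}).
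\qed

\subsection{Generation of the field algebra}
Let $\mathsf B={\rm curl}\,A$ and $\dot{\mathsf B}=i[\hf,\mathsf B]$. By a {\it field polynomial} we mean a polynomial in the operators $\partial^\alpha\mathsf B_\mu(0)$ and $\partial^\alpha\dot{\mathsf B}_\mu(0)$.

\begin{lem}\label{lie}
Let $\lambda_0<0$, and let $\chi\in C_{\rm c}^\infty(\RR)$ be supported in $\{z:|z-e-\lambda_0|<|\lambda_0|/4\}$. Then $\chi(H(p))O\Psi=0$ for every field polynomial $O$.
\end{lem}
\proof
An {\it operator of momentum} $\xi\in\RR^3$ is a family $C(P)$ of continuous operators on $\F_\infty$, regarded as maps from the fiber $P$ to the fiber $P+\xi$. Thus $(C'C)(P)=C'(P+\xi)C(P)$. Convergence means convergence for each $P$, uniformly on bounded subsets of $\F_\infty$. The operators $H,T,\pi_\mu$ have momentum zero, and
$$U_\xi(P)=1,\qquad\rho_\xi(P)=\E(P+\xi)^*\E(P)$$
have momentum $\xi$. We write $C(t)=e^{itH}Ce^{-itH}$.

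{\bf(Step 1)} Apply Lemma \ref{many} to mass insertions only, with $\kappa_i=(\omega_i,\xi_i)$ for $1\leq i\leq m$, where $m\geq m_0$, $\Im\omega_i>0$ and $\xi_i\in\RR^3$. Take $q=(\lambda,0)$ and put $\xi_0=-\sum_{i\geq1}\xi_i$. Evaluation at $s=0$ gives
\begin{equation}\label{stone}
\int\chi(e+\lambda)\,\delta(H(p)-e-\lambda)\,\E(p)^*F_I\,d\lambda=0 .
\end{equation}
Insert (\ref{GG}) for each $\G$ in $F_I$. Write $G=i\int_0^\infty e^{-it(H-z)}dt$ to the right of the insertion $0$, and $G=-i\int_0^\infty e^{it(H-z)}dt$ to its left. After the integration over $\lambda$, (\ref{stone}) takes the form $\int e^{-i\sum\omega_it_i}d\nu(t)=0$. Here $\nu$ is a polynomially bounded vector measure on $(-\infty,0]^m$ which does not depend on the $\omega_i$, and $t_i$ is the time of the insertion $i$. So $\nu=0$.

Terms containing a factor $R$ are supported where two times coincide or one time is zero. In the other terms each insertion stands to the left or to the right of all later ones, with opposite signs. So on $0>t_1>\dots>t_m$ the density of $\nu$ is a nonzero constant times
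$$\chi(H(p))\,[\cdots[\rho_{\xi_0},\rho_{\xi_1}(t_1)],\dots,\rho_{\xi_m}(t_m)]\,\Psi .$$
This vector therefore vanishes. It is smooth in $t$ by Lemma \ref{weights}, and we differentiate it at $t=0$. Applying $H(p)-e$ on the left amounts to applying ${\rm ad}_H$ to the whole bracket.

For each total momentum, take the closed span of the iterated brackets of at least $m$ operators ${\rm ad}_H^j\rho_\xi$, and call the resulting graded space $\g_m$. Every bracket is a combination of brackets nested as above. So
\begin{equation}\label{kill}
\chi(H(p))C(p)\Psi=0\quad\text{for all $C\in\g:=\textstyle\bigcap_m\g_m$ of momentum zero.}
\end{equation}
Brackets are separately continuous. Hence $[\g_m,\g_{m'}]\subset\g_{m+m'}$, and $\g$ is a Lie algebra which is invariant under ${\rm ad}_H$.

{\bf(Step 2)} Let $O,O'$ be field polynomials. By Lemma \ref{high}(4), as $\Omega\to\infty$,
\begin{align}
\Omega\,[[H,\rho_{\Omega n+\xi}],\rho_{-\Omega n}]&\to-2U_\xi,\label{l1}\\
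\Omega^{-1}[[H,U_{\Omega n+\xi}O],U_{-\Omega n}O']&\to-U_\xi(OO'+O'O),\label{l2}\\
[[H,U_{\Omega n}],U_{-\Omega n}]+2\Omega U_0&\to2T,\label{l3}\\
[[[H,U_{\Omega n+\xi}],U_{\Omega n}],U_{-2\Omega n}]-[H,U_\xi]&\to U_\xi(2n\cdot\pi+n\cdot\xi).\label{l4}
\end{align}
By (\ref{l1}) all $U_\xi$ lie in $\g_2$. By (\ref{l2}) with $O=O'=1$, if they all lie in $\g_m$, then they lie in $\g_{2m}$. So $U_\xi\in\g$. By (\ref{l3}) we have $T\in\g$, so $\g$ is invariant under ${\rm ad}_{\hf}={\rm ad}_H-{\rm ad}_T$.

Let $\mathfrak b$ be the space of operators $C$ of momentum zero with $U_\xi C\in\g$ for all $\xi$. By (\ref{l4}) it contains $1$ and $\pi_\mu$. It is invariant under ${\rm ad}_{\pi_\mu}$ and ${\rm ad}_{\hf}$. The commutators $[\pi_\mu,\pi_\nu]$ give the components of $\mathsf B(0)$, and ${\rm ad}_{\pi_\mu}$ differentiates them. So $\mathfrak b$ contains all $\partial^\alpha\mathsf B_\mu(0)$ and $\partial^\alpha\dot{\mathsf B}_\mu(0)$. The field polynomials in $\mathfrak b$ are closed under commutators and, by (\ref{l2}), under anticommutators. Hence $\mathfrak b$ contains all field polynomials, and (\ref{kill}) applies.
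\qed

\noindent{\it Proof of Theorem \ref{liou}}:
Suppose that $e>E(p)$. Apply Lemma \ref{lie} with $\lambda_0=E(p)-e$, $0\leq\chi\leq1$ and $\chi=1$ near $E(p)$. Let $\mathscr N$ be the kernel of $\chi(H(p))$ in $\tilde\F$.

{\bf(Step 1)} We show that $B\Psi\in\mathscr N$ for all $B\in B(\F_\sigma)$. Let $\mathscr D$ be the real span of the test functions of the fields $\partial^\alpha\mathsf B_\mu(0)$ and $\partial^\alpha\dot{\mathsf B}_\mu(0)$, and let $\Sigma\subset\{|k|\leq\Lambda\}$. For $g\in\mathscr D$, Lemma \ref{weights}(3) gives
$$\|\phi(g)^l\Psi\|\leq C^l\|(\hf+l\Lambda+1)^{l/2}\Psi\|\leq C_1^{l+1}l! .$$
So $t\mapsto\chi(H(p))W(tg)\Psi$ is real analytic. Its Taylor series at $0$ vanishes, and therefore $W(g)\Psi\in\mathscr N$.

The map $g\mapsto W(g)\Psi$ is continuous for the norm $\|(1+|k|^{-1/2})g\|$. In this norm $\mathscr D$ is dense among the functions supported in $\Sigma$. To see this, take a continuous real functional which annihilates $\mathscr D$, and apply it to the test function of $e^{it\hf}\mathsf B(x)e^{-it\hf}$. The result is an entire solution of the wave equation whose Cauchy data have zero Taylor series. So it vanishes, and by Fourier transformation the functional vanishes on $\Sigma$.

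Thus $W(g)\Psi\in\mathscr N$ for all Weyl operators on $\F_\sigma$. They span a strongly dense $*$-subalgebra of $B(\F_\sigma)$. The claim follows from Kaplansky's density theorem and the normality of $\Psi$.

{\bf(Step 2)} Let $\delta>0$. Photons outside $\Sigma$ enter $H(p)$ only through their energy and momentum. As $\|T(P)-T(P')\|\leq|P-P'|$, they cannot lower the infimum. Hence there are $\sigma_0>0$ and a finite sum $u$ of products of a function in $C_{\rm c}^\infty([0,\infty))$ and a finite particle vector of $\F_{\sigma_0}$, such that
$$\|u(0)\|=1,\qquad\|u\|_p^2+(u(0),\hf u(0))\leq E(p)+\delta .$$
Let $\Theta=1(H_\sigma'\leq\delta')$. If $\delta'$ and $\sigma\leq\sigma_0$ are small, the part of $\pi(p)$ acting on $\F_\sigma'$ is small in norm on ${\rm Ran}\,\Theta$. Using $u\otimes\theta$ as a trial function for $T(p)$, we get
\begin{equation}\label{trial}
(u(0)\otimes\theta,(H(p)-E(p))\,u(0)\otimes\theta)\leq2\delta\|\theta\|^2,\qquad\theta\in{\rm Ran}\,\Theta .
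\end{equation}
By (\ref{soft}) we can decrease $\sigma$ so that $\|(1-\Theta)\Psi\|\leq1/4$.

Let $(\beta_i)$ be an orthonormal basis of $\F_\sigma$ and $B_i=|u(0)\rangle\langle\beta_i|$. By normality $\sum_i\|B_i\Psi\|^2=1$, whereas $\sum_i\|(1-\Theta)B_i\Psi\|^2\leq1/16$. So for some $i$ the unit vector $\Phi=B_i\Psi/\|B_i\Psi\|$ satisfies $\|(1-\Theta)\Phi\|\leq1/4$. It lies in $\mathscr N$ by Step 1. By (\ref{trial}),
$$1=\|(1-\chi(H(p)))\Phi\|\leq\tfrac14+\|(1-\chi(H(p)))\Theta\Phi\|\leq\tfrac14+C\sqrt\delta,$$
where $C$ depends only on $\chi$. This is a contradiction for small $\delta$.
\qed

\section{Relaxation to the mass shell}
By (\ref{pull}) and (\ref{green}),
\begin{align}
a(k)H(P)&=(H(P-k)+|k|)a(k)+J(P,k),\label{pt}\\
J(P,k)&=-2h(k)\,\eps(k)\cdot\E(P-k)^*\pi(P)\E(P).\nonumber
\end{align}
By Lemma \ref{ext}, $\E(P-k)^*\pi(P)\E(P)$ is smooth and bounded with all its derivatives, uniformly in $P$ and $k\in\Sigma$.

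Write $k=rn$ and identify $\h$ with the subspace $r>0$ of $L^2(\RR\times S^2\times\{1,2\},dr\,dn)$. Then (\ref{pt}) reads $bH=H_1b+\mathsf J$, where $H_1=H(P-rn)+r$. Here $\mathsf J$ is $\max(r,0)$ times a smooth, compactly supported, operator valued function of $r$. The next lemma holds both in a single fiber and on $\HH\cong L^2(dP)\otimes\F$.

\begin{lem}\label{enss}
$H_1$ is purely absolutely continuous. For unit vectors $\psi$ whose energy and total momentum lie in a fixed compact set, the weak limit $b_+\psi=\lim_{t\to\infty}e^{itH_1}b\psi_t$ exists, and
\begin{equation}\label{enss1}
\limsup_{t\to\infty}\|(1-\Pi_l)b\psi_t\|\leq\delta_l+\|b_+\psi\|,
\end{equation}
where $\delta_l\to0$ does not depend on $\psi$.
\end{lem}
\proof
Let $y=i\partial_r$ and $f_1=f(H_1,r)$ with $f\in C_{\rm c}^\infty(\RR^2;[0,1])$. By Lemma \ref{prop}, $f_1e^{-itH_1}$ is a convolution in $y$ whose kernel decays rapidly outside $|y-t|\leq v_1|t|$. So a dense set of vectors has rapidly decaying autocorrelations, and $H_1$ is absolutely continuous. The Fourier transform of $\mathsf J$ in $r$ is $O(\langle y\rangle^{-2})$. With $c=1-v_1$ we obtain, for $t\geq0$ and $R\geq-ct$,
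\begin{equation}\label{inout}
\|1(y<-R)f_1e^{-itH_1}\mathsf J\|+\|1(y>R)f_1e^{itH_1}\mathsf J\|\leq C(1+R+ct)^{-3/2}.
\end{equation}
The vector $e^{itH_1}b\psi_t$ is bounded and has the derivative $-ie^{itH_1}\mathsf J\psi_t$. By (\ref{inout}) it converges weakly. For $d_t=b\psi_t-e^{-itH_1}b_+\psi$ we get the two formulas
$$d_t=e^{-itH_1}(b-b_+)\psi-i\int_0^te^{-isH_1}\mathsf J\psi_{t-s}\,ds=i\int_0^\infty e^{isH_1}\mathsf J\psi_{t+s}\,ds,$$
the last integral being weak. The first gives $\limsup_t\|1(y<-R)f_1d_t\|\leq CR^{-1/2}$. The second shows that $d_t=1_\Sigma d_t$ and that, for $c\tau>R$,
$$1(y>-R)f_1d_t=i\int_0^\tau1(y>-R)f_1e^{isH_1}\mathsf J\psi_{t+s}\,ds+O((c\tau-R)^{-1/2}).$$
Up to the scalar factors $\eps_\mu$, the function $f_1e^{isH_1}\mathsf J$ of $(r,n)$ is compactly supported and norm continuous, uniformly in $P$ and $s\leq\tau$. Approximating it by step functions, we see that $(1_\Sigma-\Pi_l)$ applied to the last integral tends to zero as $l\to\infty$, uniformly in $t$ and $\psi$.

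Finally $H_1b\psi_t=bH\psi_t-\mathsf J\psi_t$ is bounded, and $r\leq H_1$. So $\|(1-f_1)b\psi_t\|$ is uniformly small if $f=1$ on a large square. Choosing $f$, $R$, $\tau$ and $l$ in this order proves (\ref{enss1}).
\qed

\noindent{\it Proof of Theorem \ref{main3}}:
The operator $b_+$ intertwines $H(P)$ with the absolutely continuous operator $H_1$. So it vanishes on singular vectors of bounded energy. Let $e$ belong to the spectrum of the singular part of $H(P)$. Take singular unit vectors $\theta_j$ with spectral support in $[e-1/j,e+1/j]$. By (\ref{enss1}) there are $t_j$ such that $\psi_j=e^{-it_jH(P)}\theta_j$ satisfies $\|(1-\Pi_l)b\psi_j\|\leq\delta_l+1/j$ for $l\leq j$. The $\psi_j$ are bounded in $\F_\infty$ by Lemma \ref{weights}(2). Theorem \ref{liou} gives $e=E(P)$.
\qed

\begin{lem}\label{vac}
Let $Y$ be a bounded self-adjoint operator commuting with $H$, $\tot$ and all $W_+(g)$. Let $(y,e,p)$ belong to the joint spectrum of $(Y,H-H_+,\el)$. Then for each $\delta>0$ there is a unit vector in the joint spectral subspace where $|Y-y|$, $|H-e|$, $|\tot-p|$ and $H_+$ are all less than $\delta$.
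\end{lem}
\proof
Consider the spectral projection on which $(Y,H-H_+,\el)$ is within $\delta/2$ of $(y,e,p)$ and $H_+-H_+^\sigma<\delta/2$. It is nonzero for small $\sigma$. It commutes with $W_+(g)$ for $g$ supported in $|k|>\sigma$ (see Appendix \ref{appC}). So its range contains a vacuum of this representation, and on that vector $|P_+|\leq H_+<\delta/2$.
\qed

\noindent{\it Proof of Theorem \ref{main}}:
Let $(e,p)$ belong to the joint spectrum of $(H-H_+,\el)$. Take $\theta_j$ as in Lemma \ref{vac} with $Y=0$ and $\delta=1/j$. By (\ref{Hplus}) we have $\|b_+\theta_j\|^2\leq1/j$. As above, there are $t_j$ such that $\psi_j=e^{-it_jH}\theta_j$ satisfies (\ref{tight}). These vectors are bounded in $\F_\infty$. Since $\|H(P)-H(p)\|\leq|P-p|$, we have $(1\otimes H(p)-e)\psi_j\to0$. Theorem \ref{liou} with $\mathscr K=L^2(dP)$ gives $e=E(p)$. So the joint spectrum lies in the graph of $E$.
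\qed

\begin{lem}\label{local}
$\mathfrak A$ contains $v$, its time averages $V_\tau=\tau^{-1}\int_0^\tau e^{isH}ve^{-isH}ds$, and the operators $\int^\oplus W(e^{-ik\cdot x}f)dx$ for smooth compactly supported $f$.
\end{lem}
\proof
Integration by parts in $|k|$ gives
$$|(e^{-ik\cdot x}f,g_t)|\leq C\int_{S^2}\langle t-n\cdot x\rangle^{-2}dn\leq C'/t,$$
uniformly in $x$. This proves the last assertion. In the same way, conjugation by $W(g_t)$ adds to $A$ a classical field $\alpha_t(x)$ with $\|\alpha_t\|_{C^1}=O(1/t)$. Multiplication by $\alpha_t$ has norm $O(1/t)$ on $\HH$, on $D(T)$, and hence on $D(T^{1/2})$. So (\ref{pert}) applies on $\HH$ with $Y=-\alpha_t\cdot\pi-\pi\cdot\alpha_t+\alpha_t^2$. It shows that $[T,W(g_t)]$ and $[v,W(g_t)]$ are $O(1/t)$ in norm. The first bound gives $e^{isH}W(g_{t+s})e^{-isH}-W(g_t)=O(s/t)$ for $s\geq0$. Hence $V_\tau\in\mathfrak A$.
\qed

\noindent{\it Proof of Theorem \ref{main2}}:
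(1) Let $Y$ be a weak limit point of $e^{itH}Be^{-itH}$ as $t\to\infty$. It commutes with $\tot$ and, since $B\in\mathfrak A$, with all $W_+(g)$. So it commutes with $H_+$ and $\el$, and by Theorem \ref{main} also with $H$. Let $(y,p)$ be in the joint spectrum of $(Y,\el)$. Lemma \ref{vac} and Theorem \ref{main} give unit vectors $\theta\in{\rm Ran}\,\chi_\delta(p)$ with $|(\theta,Y\theta)-y|<\delta$. Since ${\rm Ran}\,\chi_\delta(p)$ is invariant under the time evolution, $B^-(p)\leq y\leq B^+(p)$. Therefore
\begin{equation}\label{sand}
B^-(\el)\leq Y\leq B^+(\el),
\end{equation}
which proves (1).

(2) Let $p\in\mathscr R$. By Lemma \ref{ext},
$$E(P+\xi)\leq H(P+\xi)\leq H(P)+\xi\cdot v(P)+C|\xi|^2 .$$
So for unit vectors $\theta\in{\rm Ran}\,\chi_\delta(p)$ we have $\xi\cdot((\theta,v\theta)-\nabla E(p))\geq-2\delta-o(|\xi|)$. Using both $\xi$ and $-\xi$, we get $\|\chi_\delta(v-\nabla E(p))\chi_\delta\|\to0$ as $\delta\to0$. Also $\|(1-\chi_\delta)V_\tau\chi_{\delta/2}\|\leq C/(\delta\tau)$, because $V_\tau$ commutes with $\tot$ and $\|[H,V_\tau]\|\leq2/\tau$ componentwise. For each component it follows that $V_\tau^\pm(p)=\nabla E(p)$ and that $(V_\tau^2)^+(p)\to\nabla E(p)^2$ as $\tau\to\infty$. We expand the square and use (\ref{sand}) and dominated convergence to get
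$$\lim_{\tau\to\infty}\limsup_{s\to\infty}\|(e^{isH}V_\tau e^{-isH}-\nabla E(\el))\psi\|=0 .$$
Up to $O(\tau/t)$, the operator $V_t$ is the average of $e^{isH}V_\tau e^{-isH}$ over $0\leq s\leq t$. This proves (2).
\qed

\appendix
\section{Proof of Lemma \ref{weights}}\label{appA}
Let $\Theta=\exp\vartheta(\sqrt{\hf+1})$, where $\vartheta$ is bounded, $\vartheta(0)=0$ and $0\leq\vartheta'\leq\delta$. Replacing $\hf$ by $\hf+|k|$, $k\in\Sigma$, changes $\Theta$ by a factor $1+O(\delta|k|(\hf+|k|+1)^{-1/2})$. By (\ref{pull}) and the Schwarz inequality,
$$\|\Theta^{\pm1}\pi_\mu(P)\Theta^{\mp1}-\pi_\mu(P)\|\leq C\delta .$$
Take $\delta$ and $\eta_0$ small compared with $M$. Then the real part of the form of $-\partial_s^2+X(P)$, evaluated on $\Theta^2u$ and $u$, is at least $\frac12\|\Theta u\|_{\Re P}^2$. For $u=R(P)f$ this gives
\begin{equation}\label{A1}
\|\Theta R(P)f\|_{\Re P}\leq C\|\Theta f\|_{L^2},
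\end{equation}
uniformly in $P$. For $u=\E(P)\psi$ it gives $\Re(\Theta^2\psi,T(P)\psi)\geq0$. We also have $\|\Theta\psi\|^2\leq r^{-1}\|\hf^{1/2}\Theta\psi\|^2+C_r\|\psi\|^2$ for every $r>0$. Hence, for bounded $z$,
\begin{equation}\label{A2}
\|(\hf+1)^{1/2}\Theta\psi\|\leq C\big(\|(\hf+1)^{-1/2}\Theta(H(P)-z)\psi\|+\|\psi\|\big).
\end{equation}
The constants do not depend on $\sup\vartheta$. Each power of $\hf+1$ is comparable to an increasing limit of such weights. So (\ref{A1}) and (\ref{A2}) hold for these powers as well.

Derivatives in $s$ are controlled by the equation $u''=X(P)u-f$. Then (1) follows from (\ref{A1}) and the formulas
\begin{gather*}
\E(P)\psi=e^{-s}\psi-R(P)(X(P)-1)e^{-s}\psi,\\
T(P)\psi=-(\E(P)\psi)'(0),\qquad\E(\bar P)^*f=(R(P)f)'(0).
\end{gather*}
Assertion (2) follows from (1), (\ref{A2}) and (\ref{GG}). In (3), the estimate (\ref{A2}) gives $\limsup_j\|\Theta\psi_j\|\leq C$ for every bounded $\Theta$ as above. Since the $\psi_j$ are bounded in $\F_\infty$, we conclude that
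$$\limsup_j\|(1+\hf)^{l/2}\psi_j\|\leq C\sup_{r>0}r^le^{-\delta r}\leq C\delta^{-l}l! .$$
\qed

\section{Proof of Lemma \ref{high}}\label{appB}
(1) follows from Lemma \ref{ext} and (\ref{GG}). In the bound on $\pi_\mu$ we use that $\E^*\pi_\mu\E$ is bounded and that $\pi_\mu$ maps $\mathscr V_P$ boundedly into $L^2$.

(2) Let $P$ be real and $\Omega=|P|$. On bounded subsets of $\F_\infty$ we have $(T^2-\Omega^2)\psi=O(\Omega)$, so $(T-\Omega)\psi=O(1)$ in $\F$. Write $\Omega f=Tf-(T-\Omega)f$. The second term is bounded in $L^2$. The first is bounded in $\mathscr V_P^*$, and $\E^*Tf=f(0)+\E^*f'$ is bounded.

(3) Put $P=p+\bm\kappa$. For $\psi\in\F_\infty$,
$$(T(P)+\kappa^0)(T(P)-\kappa^0)\psi=(2\bm\kappa\cdot\pi(p)+X(p))\psi,$$
and $\|(T(P)+\kappa^0)^{-1}\|\leq1/\Omega$. So $(T(P)-\kappa^0)\psi=O(1)$, and hence $(T(P)+\kappa^0)^{-1}\psi=\psi/(2\kappa^0)+O(\Omega^{-2})$. Inserting this above, we get
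\begin{equation}\label{B1}
(T(P)-\kappa^0)\psi=(\bm\kappa/\kappa^0)\cdot\pi(p)\psi+O(\Omega^{-1}).
\end{equation}
For $f\in\Ss$ apply (\ref{green}) to $w=f/(\kappa^0)^2$. Since $(-\partial_s^2+X(P))w=f+O(\Omega^{-1})$ in $\Ss$, (2) and (\ref{B1}) give
\begin{equation}\label{B2}
\E(\bar P)^*f=f(0)/\kappa^0+O(\Omega^{-2}).
\end{equation}
Let $G=G(Q_0+\kappa)$, so that $\|G\|=O(\Omega^2)$. By (\ref{GG}) and (\ref{B2}) it remains to show that $\|G\theta\|=o(\Omega^2)$ for the normal vector $\theta=\pi_\mu(p)\Psi$.

By (\ref{B1}), $G^{-1}$ converges on $\tilde\F_\infty$ to the van Hove Hamiltonian
$$K=n\cdot\pi(p)+\hf-e=d\Gamma(\nu)-n\cdot A(0)+n\cdot p-e,\qquad\nu(k)=|k|-n\cdot k .$$
Hence $GK\theta'=\theta'+o(\Omega^2)$ for every $\theta'\in\tilde\F_\infty$. Up to a phase, $e^{-itK}=W(\gamma_t)\Gamma(e^{-it\nu})$ with $|\gamma_t|=|h\,n\cdot\eps|\,|1-e^{-it\nu}|/\nu$. In particular $e^{-itK}$ preserves $\F_\infty$. We can therefore write
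$$\theta=\theta_\tau+K\theta',\qquad\theta_\tau=\frac1\tau\int_0^\tau e^{-itK}\theta\,dt,\qquad\theta'=i\int_0^\tau(1-t/\tau)e^{-itK}\theta\,dt .$$
It follows that $\limsup\Omega^{-2}\|G\theta\|\leq C\|\theta_\tau\|$.

With $c=n\cdot k/|k|$, the angular integral of $|n\cdot\eps|^2/\nu^2$, summed over polarizations, is proportional to $\int_{-1}^1(1-c^2)(1-c)^{-2}dc=\infty$. By the Riemann--Lebesgue lemma, $\|1(|k|>\sigma)\gamma_t\|\to\infty$ for $\sigma<\Lambda_0$. Now $e^{-itK}$ is a tensor product of unitaries on $\F_\sigma$ and $\F_\sigma'$, and testing on coherent vectors shows that the first factor tends weakly to zero. Since $\theta$ is normal, $(\theta,e^{-itK}\theta)\to0$. Hence $\theta_\tau\to0$ as $\tau\to\infty$.

(4) Use (\ref{B1}) and (\ref{B2}) with $\kappa=\Omega(1,n)$ and with $P$ in place of $p$. The first two errors are $O(1/\Omega)$ in $\F$. By taking adjoints, the third is $O(1/\Omega)$ in the norm $\|(1+\hf)^{-m}\cdot\|$ for some $m$. By Lemma \ref{weights}(1), all seminorms of the errors are bounded by one fixed power of $\Omega$. Interpolation gives convergence in every seminorm.
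\qed

\section{Proof of Proposition \ref{fields}}\label{appC}
In the fiber representation, the annihilation operator of $\HH$ acts as $a(k)e^{-ik\cdot x}$, where $(e^{-ik\cdot x}\psi)(P)=\psi(P+k)$. Let $a_t(g)=e^{itH}a(g_t)e^{-itH}$. By (\ref{pt}),
$$\frac d{dt}a_t(g)\psi=-ie^{itH}\int\overline{g(k)}\,J(\tot+k,k)\,e^{i(t|k|-k\cdot x)}\psi_t\,dk .$$
Two integrations by parts in $|k|$ bound its norm by $C\int_{S^2}\|\langle t-n\cdot x\rangle^{-2}\psi_t\|dn$. The same bound holds for $a_t^\dagger(g)$. Let $\psi=f(H,\tot)\psi'$, with $f\in C_{\rm c}^\infty(\RR^4)$ and $\psi'$ compactly supported in $x$. Then the bound is $O(t^{-2})$ by Lemma \ref{prop}. These vectors span a form core of $H$, and $\hf\leq H$. So $a_t(g)$ and $a_t^\dagger(g)$ converge on $D(H^{1/2})$ to $H^{1/2}$-bounded operators $a_+(g)$ and $a_+^\dagger(g)$.

The limits transform like free fields under $e^{i(tH-y\cdot\tot)}$, so they change the energy by a bounded amount. Vectors of bounded energy are therefore analytic for $\phi_+(g)=a_+(g)+a_+^\dagger(g)$, and $\phi_+(g)$ is essentially self-adjoint. Hence the Weyl operators converge strongly, and their limits satisfy the Weyl relations.

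For orthonormal $g_i$ supported in $|k|>\sigma$ we have $\sum_i\|a_+(g_i)\psi\|^2\leq\sigma^{-1}(\psi,H\psi)$. A regular representation of the Weyl relations with a densely defined number form is a multiple of the Fock representation \cite[Section 4]{DG}. So $\HH$ is the tensor product of a Fock space and the space of vacua. By covariance, $H-H_+^\sigma$ and $\tot-P_+^\sigma$ act on the second factor only, where they are the restrictions of $H$ and $\tot$. In particular $H_+^\sigma\leq H$. For $\sigma'<\sigma$, the differences $H_+^{\sigma'}-H_+^\sigma$ and $P_+^{\sigma'}-P_+^\sigma$ also act on the second factor, and $|P_+^{\sigma'}-P_+^\sigma|\leq H_+^{\sigma'}-H_+^\sigma$. All these operators commute, so they converge pointwise in a joint spectral representation. This proves the proposition.

Finally, after the unitary change of variables $P\mapsto P+k$, the vector $b_+\psi$ of Lemma \ref{enss} is the kernel of $g\mapsto a_+(|k|^{1/2}g)\psi$. Hence
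\begin{equation}\label{Hplus}
\|b_+\psi\|^2=(\psi,H_+\psi).
\end{equation}
\qed

\begin{thebibliography}{99}
\bibitem{Agm} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, {\it Ann. Scuola Norm. Sup. Pisa} {\bf 2} (1975).
\bibitem{Buc} D. Buchholz, The physical state space of quantum electrodynamics, {\it Commun. Math. Phys.} {\bf 85} (1982).
\bibitem{CS} L. Caffarelli and L. Silvestre, An extension problem related to the fractional Laplacian, {\it Comm. Partial Differential Equations} {\bf 32} (2007).
\bibitem{CFFS} T. Chen, J. Faupin, J. Fr\"ohlich and I. M. Sigal, Local decay in non-relativistic QED, {\it Commun. Math. Phys.} {\bf 309} (2012); arXiv:0911.0828.
\bibitem{CFP} T. Chen, J. Fr\"ohlich and A. Pizzo, Infraparticle scattering states in non-relativistic QED: I. The Bloch-Nordsieck paradigm, {\it Commun. Math. Phys.} {\bf 294} (2010).
\bibitem{DGK} W. De Roeck, M. Griesemer and A. Kupiainen, Asymptotic completeness for the massless spin-boson model, {\it Adv. Math.} {\bf 268} (2015).
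\bibitem{DG} J. Derezi\'nski and C. G\'erard, Spectral and scattering theory of spatially cut-off $P(\varphi)_2$ Hamiltonians, {\it Commun. Math. Phys.} {\bf 213} (2000).
\bibitem{DM} W. Dybalski and J. S. M\o ller, The translation invariant massive Nelson model: III. Asymptotic completeness below the two-boson threshold, {\it Ann. Henri Poincar\'e} {\bf 16} (2015).
\bibitem{Ens} V. Enss, Asymptotic completeness for quantum mechanical potential scattering, {\it Commun. Math. Phys.} {\bf 61} (1978).
\bibitem{FS} J. Faupin and I. M. Sigal, On Rayleigh scattering in non-relativistic quantum electrodynamics, {\it Commun. Math. Phys.} {\bf 328} (2014).
\bibitem{FGS01} J. Fr\"ohlich, M. Griesemer and B. Schlein, Asymptotic electromagnetic fields in models of quantum-mechanical matter interacting with the quantized radiation field, {\it Adv. Math.} {\bf 164} (2001).
\bibitem{FGS04} J. Fr\"ohlich, M. Griesemer and B. Schlein, Asymptotic completeness for Compton scattering, {\it Commun. Math. Phys.} {\bf 252} (2004).
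\bibitem{FMS} J. Fr\"ohlich, G. Morchio and F. Strocchi, Charged sectors and scattering states in quantum electrodynamics, {\it Ann. Phys.} {\bf 119} (1979).
\bibitem{GGT} M. Gell-Mann, M. L. Goldberger and W. Thirring, Use of causality conditions in quantum theory, {\it Phys. Rev.} {\bf 95} (1954).
\bibitem{GLZ} V. Glaser, H. Lehmann and W. Zimmermann, Field operators and retarded functions, {\it Nuovo Cimento} {\bf 6} (1957).
\bibitem{HH} T. Hidaka and F. Hiroshima, Self-adjointness of the semi-relativistic Pauli-Fierz Hamiltonian, {\it Rev. Math. Phys.} {\bf 27} (2015).
\bibitem{Hir} F. Hiroshima, Fiber Hamiltonians in non-relativistic quantum electrodynamics, {\it J. Funct. Anal.} {\bf 252} (2007).
\bibitem{Hor} L. H\"ormander, {\it The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{KM} M. K\"onenberg and O. Matte, The mass shell in the semi-relativistic Pauli-Fierz model, {\it Ann. Henri Poincar\'e} {\bf 15} (2014).
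\bibitem{MS} T. Miyao and H. Spohn, Spectral analysis of the semi-relativistic Pauli-Fierz Hamiltonian, {\it J. Funct. Anal.} {\bf 256} (2009).
\bibitem{Piz} A. Pizzo, Scattering of an infraparticle: the one particle sector in Nelson's massless model, {\it Ann. Henri Poincar\'e} {\bf 6} (2005).
\bibitem{SW} R. F. Streater and A. S. Wightman, {\it PCT, Spin and Statistics, and All That}, Benjamin, 1964.
\end{thebibliography}
\end{document}
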